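\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Ro}{\operatorname{Ro}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Diffeomorphism groups of Banach manifolds]{Reconstruction of a Banach manifold from its group of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every isomorphism between the groups $\Diff^r(M)$ and $\Diff^s(N)$, where $1\le r,s\le\infty$, is conjugation by a $C^r$ diffeomorphism, and that $r=s$, for a class of Banach manifolds which contains all real Banach spaces and all paracompact manifolds modeled on a space with a smooth bump function. It follows that (i) a Banach space is determined up to linear isomorphism by the abstract group of its $C^r$ diffeomorphisms; (ii) all automorphisms of these groups are inner; and (iii) separable infinite-dimensional Hilbert manifolds have isomorphic diffeomorphism groups exactly when they are homotopy equivalent. We also show that every automorphism of the semigroup of Fr\'echet differentiable, or of $C^k$ smooth, self-maps of an arbitrary Banach space is inner.
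\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

This paper deals with the problem of recovering an infinite-dimensional manifold, together with its differentiable structure, from the abstract group of its diffeomorphisms. Results of this kind are known as \emph{reconstruction theorems}. In finite dimensions the answer is classical. F.~Takens \cite{Takens} showed that a bijection between smooth manifolds which conjugates their diffeomorphism groups is a diffeomorphism, and R.~P.~Filipkiewicz \cite{Fil} proved that a group isomorphism $\Diff^r(M)\to\Diff^s(N)$ can exist only if $r=s$, and is then conjugation by a $C^r$ diffeomorphism. There are versions for groups preserving a geometric structure \cite{Banyaga,Rybicki}, and S.-h.~Kim, T.~Koberda and J.~de la Nuez Gonz\'alez \cite{KKN} have shown that elementary equivalence of the groups is enough when one of the manifolds is closed and connected.

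In infinite dimensions, M.~Rubin \cite{Rubin89} reconstructed manifolds over normed spaces from their homeomorphism groups. Rubin and Y.~Yomdin \cite{RY} treated groups of bi-Lipschitz and of uniformly continuous homeomorphisms, and V.~P.~Fonf and Rubin \cite{FR} gave a general criterion, for locally moving groups on first countable spaces, under which an isomorphism is induced by a homeomorphism. These results do not yield a differentiable conjugacy. A sequel on Fr\'echet differentiability is announced in the introduction of \cite{RY}, but we do not know that it has appeared. To our knowledge the analogue of Filipkiewicz's theorem has remained open, even for $\ell_2$. An older companion problem, studied by S.~Yamamuro and G.~R.~Wood, is whether every automorphism of the semigroup of differentiable self-maps of a Banach space is inner. They obtained positive answers for finite-dimensional spaces and for Fr\'echet--Montel spaces, a class containing no infinite-dimensional Banach space (see \cite{Yam}, \cite{Wood} and the references in the latter).

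We settle both problems for all Banach spaces, and the first one also for a large class of Banach manifolds. There are two obstacles. First, a space such as $\ell_1$ or $C[0,1]$ has no $C^1$ bump function \cite{DGZ}, and hence no nontrivial diffeomorphism with bounded support. Its diffeomorphism group is therefore not locally moving. We work in a coarser topology, and recover the points and the norm topology together. Second, Filipkiewicz obtains smoothness from the Bochner--Montgomery theorem \cite{BM}, by which a continuous action of a Lie group by diffeomorphisms is smooth. That theorem fails in infinite dimensions, as the action of $\R$ on $L^2(\R)$ by shifts shows. We prove that it survives for actions which are locally conjugate to the action of a Banach--Lie group on itself.

\smallskip

All Banach spaces are real and nonzero, and derivatives are taken in the sense of Fr\'echet. Manifolds are nonempty, Hausdorff and without boundary; they need not be connected or separable. The letters $r,s$ stand for positive integers or $\infty$, and $\Diff^r(M)$ is the group of all $C^r$ diffeomorphisms of a $C^r$ manifold $M$. A bump function is a nonzero real function with bounded support. We begin with the class of manifolds to be considered.

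\begin{defn}\label{def:loc}
A $C^r$ manifold $M$ modeled on a Banach space $X$ is \textbf{$C^r$ localizable} if for every $x\in M$ there are a chart $\varphi:U'\to X$ at $x$ and a $C^r$ function $\beta:X\to[0,1]$ such that $\beta(\varphi(x))>0$, $\supp\beta\subset\varphi(U')$, and $\varphi^{-1}(\supp\beta)$ is closed in $M$.
\end{defn}

Every Banach space is $C^r$ localizable: take $\beta=1$. So is every weakly open subset of a Banach space, with $\beta$ a function of finitely many functionals. If $X$ has a $C^r$ bump function, every $C^r$ manifold modeled on $X$ whose topology is regular is $C^r$ localizable. This covers all paracompact Hilbert manifolds, of finite or infinite dimension. The class is also stable under finite products.

In the situation of Definition \ref{def:loc}, we call $U=\varphi^{-1}(\{\beta>0\})$ a \emph{patch} and identify it with $\{\beta>0\}\subset X$. After a translation, a patch can be \emph{centered} at any of its points, which then becomes $0$.

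The sets $\{f\ne0\}$, $f\in C^r(M)$, are a base of a regular topology $\tau$ on $M$. It is coarser than the manifold topology and invariant under $\Diff^r(M)$. \emph{We write $\cl$ for the $\tau$-closure in the manifold; topological terms without the prefix $\tau$ refer to the manifold topology.} Multiplication by $\beta$, followed by extension by zero, turns $C^r$ functions on $X$ into $C^r$ functions on $M$ and conversely. So a patch $U$ is $\tau$-open both in $M$ and in $X$, and the two $\tau$-topologies agree on it. In particular, relatively weakly open subsets of $U$ are $\tau$-open. Since $\beta$ separates the points of $U$ from those of $M\setminus U$, the topology $\tau$ of a localizable manifold is Hausdorff. It has no isolated points.

\begin{lem}\label{lem:cutoff}
Let $U$ be a patch of a $C^r$ localizable manifold and let $O\subset U$ be $\tau$-open, with $0\in O$. There are a $C^r$ function $\alpha:X\to[0,1]$ with $\{\alpha\neq0\}\subset U$ and a $\tau$-open set $S$ with $0\in S\subset O$ such that
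\[
\cl\{\alpha\ne0\}\subset O\qquad\text{and}\qquad\alpha(tz)=1\quad\text{for all } z\in S,\ t\in[0,1].
\]
\end{lem}

\begin{proof}
Take $f_0\in C^r(X)$ with $0\in\{f_0\ne0\}\subset O$, and let $f$ be the multiple of $\beta f_0$ with $f(0)=1$. It is $C^r$ on $X$ and, extended by zero, on $M$. Put $\alpha=\chi\circ f$, where $\chi:\R\to[0,1]$ is smooth, vanishes on $(-\infty,1/4]$ and equals $1$ on $[1/2,\infty)$. Then $\cl\{\alpha\neq 0\}\subset\{f\ge1/4\}\subset O$.

Let $\rho:\R\to[0,1]$ be smooth, equal to $0$ on $[-1/2,1/2]$ and to $1$ outside $(-1,1)$. For $z\in X$ define
\[
\psi(z)=\sum_{n=0}^\infty\ \sum_{j=0}^{2^n-1}\rho\Big(8\cdot2^{n/2}\big[f((j+1)2^{-n}z)-f(j2^{-n}z)\big]\Big).
\]
Given $z_0$, the derivative of $f$ is bounded near the compact segment $[0,z_0]$. So the expressions in square brackets are $O(2^{-n})$, uniformly in $j$ and in $z$ near $z_0$, and the sum is locally finite. Thus $\psi\in C^r(X)$, and $S=\{\psi<1\}$ is $\tau$-open in $X$ and contains $0$. If $z\in S$, each bracket at level $n$ is at most $2^{-n/2}/8$ in absolute value. Expanding $t\in[0,1]$ in base $2$ we get
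\[
|f(tz)-1|\le\frac18\sum_{n\ge0}2^{-n/2}<\frac12 .
\]
Hence $\alpha(tz)=1$. In particular $S\subset O$, so $S$ is $\tau$-open in $M$.
\end{proof}

With $\alpha$ as in the lemma, consider on $X$ the $C^r$ vector fields
\begin{equation}\label{eq:fields}
z\mapsto\alpha(z)\,\omega(\ell(z))\,e\qquad\text{and}\qquad z\mapsto c\,\alpha(z)\,z,
\end{equation}
where $e\in X$, $\ell\in X^*$, $c\in\R$, and $\omega\in C^r(\R)$ is bounded. Their trajectories stay on lines, along which the fields grow at most linearly, so they are complete. Their time-one maps are $C^r$ diffeomorphisms of $X$ fixing every zero of $\alpha$. Since $\varphi^{-1}(\supp\beta)$ is closed, the restrictions of these maps to $U$ extend by the identity to elements of $G=\Diff^r(M)$.

For a $\tau$-open set $O\subset M$, let $G_O$ be the group of those $g\in G$ which fix every point outside $O$. For $x\in O$ we obtain the following facts, by working in a patch centered at $x$.
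\begin{itemize}
\item[(a)] The orbit $G_Ox$ contains a $\tau$-neighborhood of $x$. Indeed, for $e\in S$ the time-one map of $\alpha e$ sends $0$ to $e$. In particular, the orbits of $G$ are open.
\item[(b)] For every $k>0$ there is $g\in G_O$ with $g(x)=x$ and $dg(x)=kI$. Use the second field in \eqref{eq:fields} with $c=\log k$.
\item[(c)] There are $q\in G$ and a $\tau$-open neighborhood $S$ of $x$ in the patch such that $q^n(z)=2^{-n}z$ for all $z\in S$ and $n\ge0$. Use $c=-\log2$.
\end{itemize}

Finally we recall Rubin's theorem. A group of homeomorphisms of a space $Z$ is \emph{locally moving} if for every nonempty open set it has a nontrivial element which is the identity outside that set. The regular open subsets of $Z$, that is, the sets equal to the interior of their closure, form a Boolean algebra $\Ro(Z)$. Here $V\wedge W=V\cap W$, and $\neg V$ is the complement of the closure of $V$. If $Z$ is regular, $\Ro(Z)$ is a base of its topology.

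\begin{thm}[Rubin \cite{Rubin96}; see also {\cite[Section 2]{FR}}]\label{thm:rubin}
Let $G$ and $G'$ be locally moving groups of homeomorphisms of regular Hausdorff spaces $Z$ and $Z'$, and let $\Phi:G\to G'$ be a group isomorphism. There is an isomorphism of Boolean algebras $\eta:\Ro(Z)\to\Ro(Z')$ such that $\eta(gV)=\Phi(g)\eta(V)$ for all $g\in G$ and $V\in\Ro(Z)$.
\end{thm}

\section{A Takens--Filipkiewicz Theorem}

The main result of the paper is the following. No continuity of the isomorphism is assumed.

\begin{thm}\label{thm:main}
Let $M$ be a $C^r$ localizable manifold and $N$ a $C^s$ localizable manifold, where $1\le r,s\le\infty$. If $\Phi:\Diff^r(M)\to\Diff^s(N)$ is a group isomorphism, then $r=s$ and there is a unique $C^r$ diffeomorphism $h:M\to N$ such that
\[
\Phi(g)=h\circ g\circ h^{-1}\qquad\text{for every }g\in\Diff^r(M).
\]
\end{thm}

The proof has two independent parts. Proposition \ref{prop:homeo} produces $h$ as a homeomorphism, and Proposition \ref{prop:smooth} gives its smoothness.

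For the first part, we use $\Phi$ to regard $G=\Diff^r(M)$ as acting on both manifolds. By (a), both actions are locally moving for the topologies $\tau$. By Theorem \ref{thm:rubin}, we may identify $\Ro(M,\tau)$ and $\Ro(N,\tau)$ with a single Boolean algebra $\B$ on which $G$ acts. We write $V_M\subset M$ and $V_N\subset N$ for the two sets that correspond to $V\in\B$. An element $g$ is the identity on $V_M$ if and only if $gW=W$ for all $W\le V$, and the same holds for $V_N$. Therefore
\begin{equation}\label{eq:agree}
g=g'\text{ on }V_M\iff g=g'\text{ on }V_N\qquad(g,g'\in G).
\end{equation}
As $M\setminus V_M=\cl(\neg V)_M$, and likewise in $N$, it follows that $G_{V_M}=G_{V_N}$. We call this group $G_V$.

The first lemma shows that $\B$ retains some information about the manifold topologies.

\begin{lem}\label{lem:locfin}
Let $(W_k)$ be a sequence in $\B$. If the sequence $((W_k)_N)$ is locally finite in $N$, then $((W_k)_M)$ is locally finite in $M$.
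\end{lem}

\begin{proof}
Otherwise, after passing to a subsequence, there are $x\in M$ and $x_k\in(W_k)_M\setminus\{x\}$ with $x_k\to x$. Shrink each $W_k$, keeping $x_k$ in $(W_k)_M$, so that $x\notin\cl(W_k)_M$. Each of these closures then contains only finitely many $x_j$. Passing to a further subsequence and shrinking again, we may assume that the $W_k$ are pairwise disjoint.

By (b) there is $g_k\in G_{W_k}$ with $g_k(x_k)=x_k$ and $dg_k(x_k)=kI$. The sets $(W_k)_N$ are disjoint and form a locally finite sequence. So the map of $N$ which equals $g_k$ on $(W_k)_N$ for each $k$, and the identity elsewhere, is a $C^s$ diffeomorphism, that is, an element $g$ of $G$. By \eqref{eq:agree}, $g=g_k$ on $(W_k)_M$. Thus $g(x)=x$, $g(x_k)=x_k$ and $dg(x_k)=kI$, contrary to the continuity of $dg$ at $x$.
\end{proof}

For $x\in M$ let $\Nb_x=\{V\in\B:x\in V_M\}$, and define $\Nb_y$ similarly for $y\in N$. To sets $A\subset M$ and $P\subset N$ we associate
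\begin{align*}
A^\sharp&=\{y\in N:\ A\cap\cl V_M\ne\emptyset\text{ for every }V\in\Nb_y\},\\
P^\sharp&=\{x\in M:\ P\cap\cl V_N\ne\emptyset\text{ for every }V\in\Nb_x\}.
\end{align*}
These sets are $\tau$-closed, hence closed. The operation $\sharp$ is monotone and commutes with the action of $G$. In the next proof, the idea of testing a sequence by moving one subsequence and fixing another is adapted from \cite{FR}.

\begin{lem}\label{lem:key}
For every nonempty open set $O\subset M$ there is a nonempty open set $P\subset N$ such that $P\subset O^\sharp$ and $P^\sharp\subset O$.
\end{lem}

\begin{proof}
\emph{Step 1. For every $y\in N$ there is a sequence $(x_n)$ in $M$ such that}
\begin{equation}\label{eq:seq}
\text{for each }V\in\Nb_y,\qquad x_n\in\cl V_M\quad\text{for all large }n.
\end{equation}
Apply (c) in $N$ at $y$ to obtain $q$ and $S$, and choose $W\in\Nb_y$ with $\cl W_N\subset S$. Fix $x\in W_M$ and put $x_n=q^n(x)$. Given $V\in\Nb_y$, let $W_n=W\wedge\neg(q^{-n}V)$. A point of $N\setminus S$ has a neighborhood missing $W_N$. A point of $S$ has a bounded neighborhood in $S$, which $q^n$ maps into $V_N$ for all large $n$. Hence $((W_n)_N)$ is locally finite. By Lemma \ref{lem:locfin}, $x\notin(W_n)_M$ for large $n$, which means that $x_n\in\cl V_M$.

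\smallskip
\emph{Step 2. A separation property.}
From now on we work in a patch $U$ of $M$ centered at a point of $O$, and $q,S$ are given by (c) for this patch. By Lemma \ref{lem:cutoff}, there is $\alpha$ with $\alpha(0)=1$ and $K:=\cl\{\alpha\ne0\}\subset S$. Fix $e\ne0$ in the model space $X$ and let $\theta\in G$ be the time-one map of $\alpha e$. Since $\theta$ is nontrivial,
\[
P_0=\{y\in N:\theta(y)\ne y\}
\]
is a nonempty open set. Call two $\tau$-open subsets of $M$ \emph{separated} if some $g\in G$ is the identity on one of them and equals $\theta$ on the other. We claim:
\begin{equation}\label{eq:sep}
\parbox{0.82\textwidth}{If $y\in P_0$ and $Q_0,Q_1$ are separated, there is $V\in\Nb_y$ such that $\cl V_M$ misses $Q_0$ or misses $Q_1$.}
\end{equation}
Indeed, one of the elements $g$ and $\theta^{-1}g$ moves $y$; call it $g'$. Choose $V\in\Nb_y$ with $g'V\wedge V=0$. Then $g'$ has no fixed point in $V_M$, whereas it is the identity on one of the $Q_i$. So this $Q_i$ misses $V_M$, and also $\cl V_M$.

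Separated sets are obtained as follows. For $\ell\in X^*$ and a smooth $\omega:\R\to[0,1]$, let $g$ be the time-one map of $\alpha\,(\omega\circ\ell)\,e$. For $z\in U$,
\begin{equation}\label{eq:slab}
\begin{aligned}
g(z)&=z&&\text{if }\omega(\ell(z))=0,\\
g(z)&=\theta(z)&&\text{if $\omega=1$ on the segment from $\ell(z)$ to $\ell(z)+\ell(e)$.}
\end{aligned}
\end{equation}

\smallskip
\emph{Step 3. Let $A_m=\{z\in K:\|z\|\le m\}$. Then $P_0\subset\bigcup_{m\geq 1}A_m^\sharp$.}
Let $y\in P_0$ and take $(x_n)$ as in \eqref{eq:seq}. There is $V\in\Nb_y$ with $\theta V\wedge V=0$, and then $V_M\subset\{\alpha\ne0\}$. So, discarding finitely many terms, we have $x_n\in K$ for all $n$. It suffices to show that $(x_n)$ is bounded. If it is not, the uniform boundedness principle gives $\ell\in X^*$ and a subsequence, still denoted by $(x_n)$, with
\[
\ell(x_{n+1})>\ell(x_n)+2|\ell(e)|+3 .
\]
Choose $\omega$ so that, on the interval with center $\ell(x_n)$ and radius $|\ell(e)|+1$, it equals $0$ for even $n$ and $1$ for odd $n$. By \eqref{eq:slab}, the sets
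\[
Q_i=\bigcup_{n\equiv i\ (\mathrm{mod}\ 2)}\{z\in U:|\ell(z)-\ell(x_n)|<1\},\qquad i=0,1,
\]
are separated. By \eqref{eq:seq}, both meet $\cl V_M$ for every $V\in\Nb_y$. This contradicts \eqref{eq:sep}.

By Baire's theorem, we can now fix $m$ and a nonempty open set $P\subset P_0\cap A_m^\sharp$.

\smallskip
\emph{Step 4. We have $P^\sharp\subset A_m$.}
Given $x\in M\setminus A_m$, we must find $W\in\Nb_x$ with $P\cap\cl W_N=\emptyset$. If $x\notin K$, take $W\in\Nb_x$ with $W_M\cap K=\emptyset$. By \eqref{eq:agree}, $\theta$ is the identity on $\cl W_N$, so this set misses $P_0$.

If $x\in K$, then $\|x\|>m$. Take $\ell\in X^*$ of norm one and numbers $b,b'$ with $m<b<b'<\ell(x)$, and put
\[
Q_0=\{z\in U:\ell(z)<b\}\supset A_m,\qquad Q_1=\{z\in U:\ell(z)>b'\}\ni x.
\]
Let $\omega$ vanish on $(-\infty,b]$ and equal $1$ on $[b',\infty)$. Applying \eqref{eq:slab} to $\omega$ if $\ell(e)\ge0$, and to $1-\omega$ otherwise, we see that $Q_0$ and $Q_1$ are separated. Choose $W\in\Nb_x$ with $W_M\subset Q_1$, and suppose that $y\in P\cap\cl W_N$. For every $V\in\Nb_y$ we have $V\wedge W\ne0$, so $V_M$ meets $Q_1$. Also $\cl V_M$ meets $Q_0$, because $y\in A_m^\sharp$. This again contradicts \eqref{eq:sep}.

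\smallskip
Thus $P\subset A_m^\sharp$ and $P^\sharp\subset A_m$. For large $n$ we have $q^n(A_m)=2^{-n}A_m\subset O$, and then $q^n(P)$ is the required open set.
\end{proof}

\begin{prop}\label{prop:homeo}
Under the hypotheses of Theorem \ref{thm:main}, there is a homeomorphism $h:M\to N$ for the manifold topologies such that $\Phi(g)=h\circ g\circ h^{-1}$ for every $g\in G$.
\end{prop}

\begin{proof}
Say that $x\in M$ and $y\in N$ are \emph{matched} if $V\wedge W\ne0$ for all $V\in\Nb_x$ and $W\in\Nb_y$. This relation is $G$-invariant. We first show that it implies $\Nb_x=\Nb_y$, using Rubin's device of detecting neighborhoods by orbits \cite{Rubin89}. Suppose that $x,y$ are matched and $V\in\Nb_x\setminus\Nb_y$. Then $G_V$ fixes $y$, so all points of $G_Vx$ are matched with $y$. By (a), this orbit contains $W_M$ for some $W\ne0$. Shrinking $W$ around a point of $W_N\setminus\{y\}$, we may assume that $\neg W\in\Nb_y$. But then no point of $W_M$ is matched with $y$, a contradiction. Hence $\Nb_x\subset\Nb_y$, and equality follows by symmetry.

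Since both topologies $\tau$ are Hausdorff, the relation is the graph of an equivariant bijection $h$ from an invariant subset of $M$ onto an invariant subset of $N$. Moreover, $h(x)\in A^\sharp$ whenever $x\in A$ and $h(x)$ is defined.

Let $O\subset M$ be nonempty and open. Applying Lemma \ref{lem:key} alternately to $\Phi$ and to $\Phi^{-1}$, we choose nonempty open sets $O_1\subset O$, $P_1$, $O_2$, $P_2,\dots$ with
\[
P_n\subset O_n^\sharp,\qquad P_n^\sharp\subset O_n,\qquad O_{n+1}\subset P_n^\sharp,\qquad O_{n+1}^\sharp\subset P_n .
\]
Each set may be shrunk at the moment it is chosen. So we can arrange that $O_1$ and $P_1$ lie in closed coordinate balls and that, in these coordinates, the diameters of $O_n$ and $P_n$ tend to $0$. We have
\[
O_{n+1}\subset P_n^\sharp\subset O_n\qquad\text{and}\qquad P_{n+1}\subset O_{n+1}^\sharp\subset P_n,
\]
where the middle sets are closed. By completeness there are $x\in\bigcap_nO_n$ and $y\in\bigcap_nP_n$. If $V\in\Nb_x$, then $\cl V_N$ meets every $P_n$, because $x\in P_n^\sharp$. Hence $y\in\cl V_N$. This shows that $x$ and $y$ are matched.

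The domain of $h$ is therefore dense. It is also invariant, and the orbits of $G$ are open, so it is all of $M$. In the construction above we now have $h(O_{n+1})\subset O_{n+1}^\sharp\subset P_n$ for all $n$, so $h$ is continuous at $x\in O$. The set of continuity points of $h$ is thus dense and invariant, and $h$ is continuous everywhere. By symmetry, $h$ is onto and $h^{-1}$ is continuous.
\end{proof}

We turn to smoothness. We say that a map is \emph{of class $D^k$} if it is $k$ times Fr\'echet differentiable. For the rest of the paper, $\mathcal C$ denotes one of the classes $D^k$ $(1\le k<\infty)$ or $C^k$ $(1\le k\le\infty)$. We write $\lambda_a(b)=ab$ for the left translations of a group. Only the additive group of a Banach space is needed for Theorem \ref{thm:main}, but the induction on $k$ passes through non-commutative groups.

\begin{prop}\label{prop:smooth}
Let $\Omega$ be an open subset of a Banach--Lie group $\Gamma$, and let $h$ be a homeomorphism of $\Omega$ onto an open subset of a Banach space $Y$. Suppose that for every $a\in\Gamma$ the map
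\[
\sigma_a=h\circ\lambda_a\circ h^{-1}
\]
is of class $\mathcal C$ on its domain $h(\Omega\cap a^{-1}\Omega)$. Then $h$ and $h^{-1}$ are of class $\mathcal C$.
\end{prop}

Category arguments for group actions are classical (see \cite{BM,CM}), and the telescoping in Step 2 below is familiar from the work of Birkhoff and Enflo on Hilbert's fifth problem (see \cite[Chapter 17]{BL}). The main point is Step 1, which gives continuity of the derivatives in the operator norm.

\begin{proof}
For $a,b\in\Omega$ put $R(a,b)=d\sigma_{ab^{-1}}(h(b))$. By the chain rule, $R(a,b)R(b,c)=R(a,c)$ and $R(a,a)=I$, so $R(a,b)\in\GL(Y)$. For any $a_0\in\Omega$ we may \emph{recenter at $a_0$}, that is, replace $h$ by $a\mapsto h(a_0a)-h(a_0)$. This preserves the hypothesis and replaces $R(a,b)$ by $R(a_0a,a_0b)$. So we assume that $1\in\Omega$ and $h(1)=0$, and we put $J(a)=R(a,1)=d\sigma_a(0)$. Then
\begin{equation}\label{eq:cocycle}
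d\sigma_a(h(b))=R(ab,b)=J(ab)J(b)^{-1}\qquad(b,\,ab\in\Omega).
\end{equation}

\smallskip
\emph{Step 1. The map $J$ has a point of continuity for the operator norm.}
Choose an open set $\Omega_0\ni1$ with $\Omega_0\Omega_0\subset\Omega$, and let $B_Y$ be the closed unit ball of $Y$. We consider only integers $m$ so large that $m^{-1}B_Y\subset h(\Omega_0)$. The sets $E_m=h^{-1}(m^{-1}B_Y)$ form a neighborhood base at $1$. The sets
\[
Z_m=\{a\in\Omega_0:\ \|h(ab)-h(a)\|\le m\|h(b)\|\text{ for all }b\in E_m\}
\]
are closed in $\Omega_0$. They cover it, because $h(ab)=\sigma_a(h(b))$ and $\sigma_a$ is differentiable at $0$. By Baire's theorem some $Z_m$ has an interior point. Hence there are a nonempty open set $\Omega_1$ and $m_1\ge m$ such that $\Omega_1E_{m_1}\subset Z_m$ and $\|\Ad(b^{-1})\|\le2$ for $b\in E_{m_1}$.

Let $\ell_\infty(B_Y,Y)$ be the space of bounded maps $B_Y\to Y$ with the supremum norm. For $j\ge m_1$ define $J_j:\Omega_1\to\ell_\infty(B_Y,Y)$ by
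\[
J_j(a)(w)=j\big[\sigma_a(w/j)-\sigma_a(0)\big]=j\big[h\big(a\,h^{-1}(w/j)\big)-h(a)\big].
\]
Note that $\|J_j(a)\|\le m$. By Fr\'echet differentiability, $J_j(a)\to J(a)|_{B_Y}$ in $\ell_\infty(B_Y,Y)$ for each $a\in\Omega_1$.

Each $J_j$ is continuous. Indeed, $b^{-1}\exp(\xi)b=\exp(\Ad(b^{-1})\xi)$, so $b^{-1}ub\to1$ as $u\to1$, uniformly in $b\in E_j$. For $a\in\Omega_1$ and $b\in E_j$ we have $ab\in Z_m$ and $aub=(ab)(b^{-1}ub)$. Consequently, for $u$ near $1$,
\[
\sup_{b\in E_j}\|h(aub)-h(ab)\|\le m\sup_{b\in E_j}\|h(b^{-1}ub)\|,
\]
and the right side tends to $0$ as $u\to1$. Thus $J_j(au)\to J_j(a)$.

A pointwise limit of a sequence of continuous maps from a nonempty Baire space into a metric space has a point of continuity. So $J$ is continuous at some $a_0\in\Omega_1$, and $R(a,b)=J(a)J(b)^{-1}\to I$ as $a,b\to a_0$. We recenter at $a_0$. From now on,
\begin{equation}\label{eq:Rcont}
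\|R(a,b)-I\|\to0\qquad\text{as }a,b\to1.
\end{equation}

\smallskip
\emph{Step 2. The case $\mathcal C=D^1$.}
Apply the mean value inequality to $w\mapsto\sigma_a(w)-w$ on the segment $[0,h(b)]$. By \eqref{eq:cocycle} and \eqref{eq:Rcont}, for every $\varepsilon>0$ we get
\begin{equation}\label{eq:almost}
\|h(ab)-h(a)-h(b)\|\le\varepsilon\|h(b)\|\qquad\text{for all $a,b$ close enough to }1.
\end{equation}
Let $f=h\circ\exp$, restricted to an open ball about $0$ in the Lie algebra $\mathfrak g$ on which it is a homeomorphism onto a neighborhood of $0$ in $Y$. Summing \eqref{eq:almost} for $a=\exp(iu)$, $0\le i<n$, and $b=\exp u$, we find $\delta(\varepsilon)>0$ such that
\begin{equation}\label{eq:tele}
\|f(nu)-nf(u)\|\le\varepsilon n\|f(u)\|\qquad\text{whenever }n\|u\|\le\delta(\varepsilon).
\end{equation}
Put $\delta_0=\delta(1/2)$. We may assume that $f$ is bounded on $\{\|u\|\le\delta_0\}$ and that $\delta(\varepsilon)\le\delta_0$ for all $\varepsilon$. Since $f^{-1}$ is continuous at $0$, the function $\|f\|$ is bounded away from zero on $\{\delta_0/2\le\|u\|\le\delta_0\}$. If $0<\|u\|\le\delta_0$ and $n=\lfloor\delta_0/\|u\|\rfloor$, then $nu$ lies in this shell, and \eqref{eq:tele} gives $\frac n2\|f(u)\|\le\|f(nu)\|\le\frac{3n}2\|f(u)\|$. So there are $c_1,c_2>0$ with
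\begin{equation}\label{eq:bilip}
c_1\|u\|\le\|f(u)\|\le c_2\|u\|\qquad(\|u\|\le\delta_0).
\end{equation}
Now \eqref{eq:tele}, applied to $u/n$, yields
\begin{equation}\label{eq:cauchy}
\|f(u)-nf(u/n)\|\le\varepsilon c_2\|u\|\qquad(\|u\|\le\delta(\varepsilon),\ n\ge1).
\end{equation}
Using this with $2^{-j}u$ in place of $u$, we see that $(2^jf(2^{-j}u))_j$ is a Cauchy sequence for every $u\in\mathfrak g$. Call its limit $Lu$. By \eqref{eq:bilip} and \eqref{eq:cauchy},
\begin{equation}\label{eq:L}
c_1\|u\|\le\|Lu\|\le c_2\|u\|,\qquad f(u)=Lu+o(\|u\|)\quad\text{as }u\to0.
\end{equation}

For $u,v\in\mathfrak g$ and $t\to0$, write $\exp(t(u+v))=\exp(tu)\exp(tv)\exp(\xi_t)$ with $\xi_t=o(t)$. Two applications of \eqref{eq:almost}, together with \eqref{eq:bilip}, give $f(t(u+v))=f(tu)+f(tv)+o(t)$. Hence $L$ is additive. By \eqref{eq:L} it is continuous, so it is linear, and it is injective with closed range. Given $w\in Y$, write $tw=f(u_t)$ for small $t>0$. Then $u_t=O(t)$ by \eqref{eq:bilip}, so $w=\lim_{t\to0}L(u_t/t)$. Thus $L:\mathfrak g\to Y$ is an isomorphism. It follows from \eqref{eq:bilip} and \eqref{eq:L} that $f$ and $f^{-1}$ are differentiable at $0$.

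So $h$ is differentiable at $1$ and $h^{-1}$ is differentiable at $0$. For $a\in\Omega$ we have $h=\sigma_a\circ h\circ\lambda_{a^{-1}}$ near $a$, and $h^{-1}=\lambda_a\circ h^{-1}\circ\sigma_{a^{-1}}$ near $h(a)$. Therefore $h$ and $h^{-1}$ are differentiable everywhere, and
\begin{equation}\label{eq:dh}
dh(a)=J(a)\circ L\circ d\lambda_{a^{-1}}(a).
\end{equation}

\smallskip
\emph{Step 3. The case $\mathcal C=C^1$.}
By \eqref{eq:Rcont}, $J$ is continuous at $1$. Since $J(ab)=d\sigma_a(h(b))J(b)$ and $d\sigma_a$ is now continuous, $J$ is continuous at every $a\in\Omega$. By \eqref{eq:dh}, $h$ is $C^1$, and hence so is $h^{-1}$.

\smallskip
\emph{Step 4. Higher orders.}
Let $\mathcal C$ be $D^k$ or $C^k$ with $2\le k<\infty$, and let $\mathcal C'$ be $D^{k-1}$ or $C^{k-1}$, respectively. Assume the proposition for $\mathcal C'$ and all $\Gamma$ and $Y$. By Step 3, $J$ is continuous. Hence
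\[
H(b,T)=\big(h(b),\,J(b)T^{-1}\big)
\]
is a homeomorphism from the open subset $\Omega\times\GL(Y)$ of the Banach--Lie group $\Gamma\times\GL(Y)$ onto the open subset $h(\Omega)\times\GL(Y)$ of the Banach space $Y\times\mathcal L(Y)$. By \eqref{eq:cocycle}, it conjugates the left translation by $(a,A)$ to the map
\[
(y,T)\mapsto\big(\sigma_a(y),\,d\sigma_a(y)\,T A^{-1}\big),
\]
which is of class $\mathcal C'$. So $H$ is of class $\mathcal C'$, and so is $J$. By \eqref{eq:dh}, $h$ is of class $\mathcal C$. Since $h$ is a $C^1$ diffeomorphism, $h^{-1}$ is of class $\mathcal C$ too. This completes the induction, and the case $C^\infty$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Replacing $\Phi$ by $\Phi^{-1}$ if necessary, we may assume that $r\le s$. Let $h$ be given by Proposition \ref{prop:homeo}. Fix $x\in M$, a patch centered at $x$, and $\alpha$ as in Lemma \ref{lem:cutoff}. Choose an open ball $\Omega$ about $0$ in the model space $X$ such that $\alpha=1$ on $\Omega$ and $h(\Omega)$ lies in the domain of a chart of $N$. We read $h|_\Omega$ in these coordinates.

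For $v\in X$, let $g_v\in G$ be the time-one map of $\alpha v$. Since $\Omega$ is convex, $g_v(z)=z+v$ whenever $z$ and $z+v$ belong to $\Omega$. Thus the conjugate by $h|_\Omega$ of the translation by $v$ is a restriction of $\Phi(g_v)$, and so it is $C^s$. By Proposition \ref{prop:smooth} with $\Gamma=(X,+)$, the map $h|_\Omega$ is a $C^s$ diffeomorphism in these coordinates. As $x$ is arbitrary, $h:M\to N$ is a $C^r$ diffeomorphism.

Suppose that $r<s$. Choose $e\in X$ and $\ell\in X^*$ with $\ell(e)=1$, and a bounded $\omega\in C^r(\R)$ with $\omega(t)=|t|^{r+1/2}$ near $0$. The time-one map $g\in G$ of $\alpha\,(\omega\circ\ell)\,e$ fixes $0$, and integrating along $\R e$ gives
\[
\ell(g(te))-t=t^{r+1/2}(1+o(1))\qquad\text{as }t\to0^+.
\]
By Taylor's formula, $g$ is not $C^{r+1}$ near $0$. But $g=h^{-1}\circ\Phi(g)\circ h$ is $C^s$ near $0$ in our coordinates. This contradiction shows that $r=s$.

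For uniqueness, let $p$ be a bijection of $M$ which commutes with $G$, and suppose that $p(x)\ne x$. By (a), some $g\in G$ moves $x$ and fixes $p(x)$. Then $p(g(x))=g(p(x))=p(x)$, which is impossible. Hence $p$ is the identity.
\end{proof}

\begin{rem}
Localizability serves to provide diffeomorphisms supported in a chart. We make no claim about manifolds without this property, such as bounded open subsets of $\ell_1$. Proposition \ref{prop:smooth}, on the other hand, requires nothing of the spaces involved. It implies that a Banach--Lie group has only one $C^k$ Banach manifold structure which induces its topology and for which all left translations are $C^k$.
\end{rem}

We close with some consequences. The first is the case $M=N$ of Theorem \ref{thm:main}.

\begin{cor}
If $M$ is a $C^r$ localizable manifold, every automorphism of the group $\Diff^r(M)$ is inner.
\end{cor}

By Kadec's theorem all separable infinite-dimensional Banach spaces are homeomorphic, so their homeomorphism groups are isomorphic. Diffeomorphism groups behave quite differently, since the derivative of a diffeomorphism is a linear isomorphism.

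\begin{cor}
Let $X$ and $Y$ be arbitrary Banach spaces. The groups $\Diff^r(X)$ and $\Diff^s(Y)$ are isomorphic if and only if $r=s$ and $X$ and $Y$ are isomorphic as Banach spaces.
\end{cor}

Separable metrizable $C^\infty$ manifolds modeled on $\ell_2$ are $C^\infty$ diffeomorphic as soon as they are homotopy equivalent \cite{BK,EE}. This gives the following classification.

\begin{cor}
Let $M$ and $N$ be separable metrizable $C^\infty$ manifolds modeled on $\ell_2$. The groups $\Diff^r(M)$ and $\Diff^s(N)$ are isomorphic if and only if $r=s$ and $M$ and $N$ are homotopy equivalent.
\end{cor}

Finally we come to the problem studied by Yamamuro and Wood. Let $\mathcal C(X,X)$ be the semigroup, under composition, of all maps $X\to X$ of class $\mathcal C$.

\begin{cor}
Let $X$ and $Y$ be arbitrary Banach spaces, and let $\mathcal C$ be $D^k$ $(1\le k<\infty)$ or $C^k$ $(1\le k\le\infty)$. Every semigroup isomorphism $\Phi:\mathcal C(X,X)\to\mathcal C(Y,Y)$ has the form $\Phi(f)=h\circ f\circ h^{-1}$, where $h:X\to Y$ is a bijection and $h,h^{-1}$ are of class $\mathcal C$. In particular, every automorphism of $\mathcal C(X,X)$ is inner.
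\end{cor}

\begin{proof}
The first step is standard (see \cite{Yam,Wood}). The constant maps are the elements $f$ with $f\circ g=f$ for all $g$. So $\Phi$ induces a bijection $h:X\to Y$, and $\Phi(f)=h\circ f\circ h^{-1}$. By Proposition \ref{prop:smooth} and symmetry, it remains to prove that $h$ is continuous.

Let $y^*\in Y^*$ and let $F\subset\R$ be closed. Since $F$ is the zero set of a smooth function, $(y^*)^{-1}(F)$ is the zero set of $\Phi(f)$ for some $f\in\mathcal C(X,X)$. Its preimage under $h$ is the closed set $f^{-1}(h^{-1}(0))$. Thus $y^*\circ h$ is continuous.

Fix $e\in X$ and $\ell\in X^*$ with $\ell(e)=1$. The curve $\gamma(t)=h(te)$ is weakly continuous, so it lies in the closed linear span of $\gamma(\mathbb Q)$, which is separable. For each $n$, the line is therefore covered by countably many preimages under $\gamma$ of closed balls of radius $1/n$. These preimages are closed, so the union of their interiors is dense and open. At a point common to all these dense open sets, $\gamma$ is norm continuous. Since $h$ conjugates translations to continuous maps, $\gamma$ is norm continuous everywhere.

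Now let $x_n\to x$ in $X$. It is enough to show that $h(x_n)\to h(x)$ along a subsequence, so we may assume that $\|x_n-x\|\le2^{-n}$. Take a smooth function $\rho$ supported in $[-1,1]$ with $\rho(0)=1$. The curve
\[
\kappa(t)=x+\sum_{n\ge1}\rho\big(4n(n+1)(t-1/n)\big)(x_n-x)
\]
is $C^\infty$, with $\kappa(1/n)=x_n$ and $\kappa(0)=x$. We have $\kappa\circ\ell\in\mathcal C(X,X)$, and $h\circ\kappa=\Phi(\kappa\circ\ell)\circ\gamma$ is continuous. Hence $h(x_n)\to h(x)$.
\end{proof}

\end{document}
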